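\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\title{Groups with minimal Martin boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\Ch{\mathcal{C}}
\newcommand\Gb{\overline{\Gamma}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Dehn}{Dehn}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{definition}
\newtheorem{hyp}{Assumption}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

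\begin{document}

\begin{abstract}
For a finitely supported random walk on a hyperbolic group, on a free product of abelian groups, or on a group hyperbolic relative to virtually abelian subgroups, every point of the Martin boundary is known to be minimal.
We study the converse problem, for an arbitrary non-amenable finitely generated group.
We show that if one irreducible finitely supported random walk has minimal Martin boundary, then the group is finitely presented and of type $\mathrm F_\infty$, its Dehn function is subexponential and it is bi-exact.
The same holds for walks with drift or killing on any finitely generated group.
We deduce that in several large classes of groups, the known examples are the only ones.
\end{abstract}

\maketitle

\section{Introduction}\label{SectionIntroduction}
This article asks which groups carry a finitely supported random walk whose Martin boundary is minimal.
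We show that this property of harmonic functions forces the group to share several features of non-positively curved groups, beginning with finite presentability.
No geometric assumption is made on the group, and the walk need not be symmetric.

\subsection{Random walks with minimal Martin boundary}
Every positive harmonic function of a transient random walk is an integral of Martin kernels, and only the minimal kernels are needed in this representation.
We say that the Martin boundary is \emph{minimal} if all its points are minimal.
Positive harmonic functions are then in bijection with non-zero finite measures on the whole boundary.
Definitions are recalled in Section~\ref{SectionMartin}.

In the abelian case, the Martin boundary of a non-centered walk is a sphere, by the theorem of P.~Ney and F.~Spitzer \cite{NeySpitzer}, and it is minimal.
In the hyperbolic case, it is the Gromov boundary and it is again minimal.
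This was proved by Y.~Derriennic for free groups \cite{Derriennic1} and by A.~Ancona in general \cite{Ancona}.

Free products of abelian groups combine these two behaviours.
After the work of W.~Woess on adapted walks \cite{Woess}, M.~Dussaule showed in \cite{Dussaule} that for any irreducible finitely supported walk on such a group, the Martin boundary is the $\mathrm{CAT}(0)$ boundary and is minimal.
M.~Dussaule, I.~Gekhtman, V.~Gerasimov and L.~Potyagailo then proved minimality for all non-elementary groups that are hyperbolic relative to virtually abelian subgroups \cite{DGGP}.

Non-minimal points are known to occur for certain walks on products of two trees \cite{PicardelloWoess} and on lamplighter groups \cite{BrofferioWoess}.
They were found by computing asymptotics of the Green function, which is possible only for very special groups and measures.
Our aim is to find obstructions that require no such computation.

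Let $\Gamma$ be an infinite finitely generated group.
Let $\mu$ be a finitely supported non-negative measure on $\Gamma$, of total mass at most 1.
We always assume that $\mu$ is \emph{irreducible}, that is, its support generates $\Gamma$ as a semigroup.

\begin{hyp}\label{hyp}
At least one of the following holds.
\begin{enumerate}
\item[(a)] The group $\Gamma$ is non-amenable.
\item[(b)] The total mass of $\mu$ is smaller than 1.
\item[(c)] The measure $\mu$ is non-centered: there is a homomorphism $\varphi:\Gamma\to\R$ with $\sum_g\mu(g)\varphi(g)\neq0$.
\end{enumerate}
\end{hyp}

Thus only centered probability measures on amenable groups are left out.
Here is our main result.

\begin{theorem}\label{theorem1}
Let $\mu$ be an irreducible, finitely supported measure on $\Gamma$ satisfying Assumption~\ref{hyp}.
If the Martin boundary of $(\Gamma,\mu)$ is minimal, then the following hold.
\begin{enumerate}
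\item The group $\Gamma$ is finitely presented and its Dehn function is subexponential:
$$\lim_{n\to\infty}\tfrac1n\log\bigl(1+\Dehn(n)\bigr)=0.$$
\item The group $\Gamma$ is of type $\mathrm F_\infty$.
\item The group $\Gamma$ is bi-exact. In particular, the centralizer of every infinite subgroup is amenable.
\end{enumerate}
\end{theorem}

In particular, such a group has solvable word problem, and there are only countably many of them.
We know of no earlier result that derives a finiteness property or an isoperimetric inequality from minimality of the Martin boundary.

The three obstructions complement each other.
The group $BS(1,2)$ is of type $\mathrm F_\infty$ and bi-exact, but its Dehn function is exponential.
The subgroup of a hyperbolic group found by N.~Brady \cite{Brady} is bi-exact and has polynomially bounded Dehn function \cite{GerstenShort}, but it is not of type $\mathrm F_3$.
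The product $\mathbb F_2\times\Z$ satisfies (1) and (2), but not (3).

\begin{coro}\label{coro1}
On each of the following groups, every irreducible, finitely supported measure satisfying Assumption~\ref{hyp} has a non-minimal Martin point:
\begin{itemize}
\item groups that are not finitely presented, such as all wreath products $A\wr B$ with $A$ non-trivial and $B$ infinite \cite{GBaumslag};
\item the subgroups of hyperbolic groups that are not of type $\mathrm F_\infty$, such as those of \cite{Rips,Brady,LlosaPy};
\item groups whose Dehn function is at least exponential, such as $BS(m,n)$ with $|m|\neq|n|$, lattices in $\mathrm{Sol}$ and $\mathrm{SL}_3(\Z)$ \cite{Epstein};
\item groups containing $\mathbb F_2\times\Z$.
\end{itemize}
\end{coro}

Combined with known algebraic results, Theorem~\ref{theorem1} gives an exact converse to \cite{Dussaule,DGGP} in several classes of groups.

\begin{theorem}\label{theorem2}
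Let $\Gamma$ be a non-amenable finitely generated group of one of the following types: a virtually compact special group, a Coxeter group, the fundamental group of a closed orientable aspherical $3$-manifold, a residually free group, a lacunary hyperbolic group, or a subgroup of a hyperbolic group of cohomological dimension $2$.
The following are equivalent.
\begin{enumerate}
\item[(i)] Some irreducible, finitely supported probability measure on $\Gamma$ has minimal Martin boundary.
\item[(ii)] Every such measure has minimal Martin boundary.
\item[(iii)] The group $\Gamma$ is hyperbolic relative to a possibly empty family of virtually abelian subgroups.
\end{enumerate}
\end{theorem}

For instance, among non-abelian right-angled Artin groups, minimality holds exactly for free products of free abelian groups.
It is natural to ask whether Theorem~\ref{theorem2} holds for all non-amenable groups.
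We do not prove this, and we do not know whether the Dehn function in Theorem~\ref{theorem1} must be polynomially bounded.

Let us describe the proofs.
Minimality is used in the following form: two walks that start at neighboring points and are conditioned to reach the same target can be coupled, in a time that does not depend on the target (Proposition~\ref{propcoupling}).

\begin{itemize}
\item For the Dehn function, we close up an arbitrary path with a walk conditioned to return to the identity.
A cutoff of the area of the resulting loop defines a bounded martingale with small increments.
Such a martingale stays away from its extreme values with a probability that decays at a small exponential rate.
On the other hand, the loop closes at a fixed exponential rate.
Hence the law of the area cannot be spread over exponentially many values.
\item For type $\mathrm F_\infty$, we show that conditioned walks are almost geodesic for the Green distance.
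We then contract cycles along almost geodesics, by induction on the dimension.
To pass from one dimension to the next, we need fillings of bounded size.
We get them by compactness, after extending the construction to targets in the Martin boundary.
\item For bi-exactness, we observe that the Martin compactification is small at infinity.
The amenability of the action on a compact invariant space of minimal harmonic functions is due to P.~Biane and E.~Germain \cite{BianeGermain}, so this part is a short complement to their work.
\end{itemize}

Several other ideas have earlier sources.
Proposition~\ref{propcoupling} is a uniform version of the zero-two law \cite{Derriennic2}, and the entropy computation in Lemma~\ref{lemmamean} is modelled on \cite{KaimanovichVershik}.
Pushing loops towards a base point is the method J.~Cannon used for almost convex groups \cite{Cannon}.
For word metrics, C.~Webster and A.~Winchester \cite{WebsterWinchester} showed that all horofunctions are Busemann points exactly when geodesics to far targets can be made to merge.
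This is a deterministic counterpart of the coupling property.

\subsection{Martin kernels and minimal harmonic functions}\label{SectionMartin}
The \emph{weight} of a path $x_0,\dots,x_n$ in $\Gamma$ is $\prod_i\mu(x_i^{-1}x_{i+1})$.
The Green function and the Martin kernel are
$$G(x,y)=\sum_{n\geq0}\mu^{*n}(x^{-1}y),\qquad K(x,y)=\frac{G(x,y)}{G(e,y)}.$$
They are finite under Assumption~\ref{hyp}.
The Martin compactification $\Gb=\Gamma\cup\partial\Gamma$ is a compact metrizable space in which $\Gamma$ is discrete, open and dense.
Each function $K(x,\cdot)$ extends continuously to $\Gb$, and these extensions separate the points of $\partial\Gamma$.
Left multiplication extends to an action of $\Gamma$ on $\Gb$ by homeomorphisms.
We refer to \cite{Sawyer} for these facts.

A function $h$ is harmonic if $h(x)=\sum_z\mu(x^{-1}z)h(z)$ for every $x$.
Since $\mu$ is finitely supported, $K(\cdot,\xi)$ is harmonic for every $\xi\in\partial\Gamma$.
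The point $\xi$ is \emph{minimal} if every non-negative harmonic function bounded above by a multiple of $K(\cdot,\xi)$ is proportional to it.

\subsection{Finiteness properties and bi-exactness}\label{SectionDefinitions}
Given a presentation of $\Gamma$, the \emph{area} of a word representing the identity is the least number of conjugates of relators and their inverses whose product is this word.
For a finite presentation, $\Dehn(n)$ is the largest area of such a word of length at most $n$.
Being subexponential does not depend on the finite presentation.

A group is of type $\mathrm F_\infty$ if it has a classifying space with finitely many cells in each dimension.
Fix a word metric.
For a non-empty set $A\subset\Gamma$ and $k\geq0$, let $\Ch_k^r(A)$ be the free abelian group on the tuples $(x_0,\dots,x_k)\in A^{k+1}$ of diameter at most $r$.
We call these tuples simplices.
Set $\Ch_{-1}^r(A)=\Z$ and use the usual augmented boundary operator $\partial$.
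If $\diam A\leq r$, this complex is acyclic, since one can cone off at any point of $A$.
We will use the following criterion of K.~Brown (see \cite[Theorem~2.2]{Brown1} and \cite[Chapter~VIII]{Brown2}).

\begin{prop}\label{propBrown}
Let $\Gamma$ be finitely presented.
Assume that for all $k$ and $r$ there is $R$ such that every cycle of $\Ch_k^r(\Gamma)$ bounds in $\Ch_{k+1}^R(\Gamma)$.
Then $\Gamma$ is of type $\mathrm F_\infty$.
\end{prop}

Finally, an equivariant compactification $Y$ of $\Gamma$ is \emph{small at infinity} if $y_n\to\xi\in Y\setminus\Gamma$, with $y_n\in\Gamma$, implies $y_ng\to\xi$ for every $g\in\Gamma$.
The action on $Y$ is \emph{amenable} if there are continuous maps $m_n:Y\to\mathrm{Prob}(\Gamma)$ such that $\sup_{\omega}\|g\,m_n(\omega)-m_n(g\omega)\|_1\to0$ for every $g$.
A group is \emph{bi-exact} if it has a compactification with both properties.
This notion comes from the work of N.~Ozawa \cite{Ozawa}; see \cite[Chapter~15]{BrownOzawa} for equivalent definitions.

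\medskip
Section~\ref{SectionConditioned} introduces conditioned walks and proves the coupling property.
The three parts of Theorem~\ref{theorem1} are proved in Sections~\ref{SectionDehn}, \ref{SectionFinfty} and~\ref{SectionBiexact} respectively.
The last section also contains the proof of Theorem~\ref{theorem2}.

\section{Conditioned random walks}\label{SectionConditioned}

\subsection{The Green distance}
We begin with a normalization.

\begin{lem}\label{lemmareduction}
To prove Theorem~\ref{theorem1}, we may assume that $\mu(e)\geq1/2$ and that there is $\theta\in(0,1)$ such that
\begin{equation}\label{equationgap}
\mu^{*n}(g)\leq\theta^n\quad\text{for all }n\geq0\text{ and }g\in\Gamma.
\end{equation}
\end{lem}

\begin{proof}
In case (c), the measure $\mathrm e^{t\varphi}\mu$ has mass smaller than 1 for some small $t$.
Passing to this measure multiplies Martin kernels and harmonic functions by $\mathrm e^{-t\varphi}$, so it preserves minimality.
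We are thus in case (a) or (b).

Replacing $\mu$ with $\frac12(\delta_e+\mu)$ doubles the Green function and does not change harmonic functions.
If the mass is smaller than 1, we take it as $\theta$.
Otherwise, $\Gamma$ is non-amenable, and the convolution operator on $\ell^2(\Gamma)$ is a convex combination of translations, one of which is the identity.
If its norm were 1, uniform convexity would give almost invariant unit vectors, contradicting non-amenability.
We take this norm as $\theta$.
\end{proof}

\emph{Until the end of the proof of Theorem~\ref{theorem1}, we assume that $\mu$ is normalized in this way and that its Martin boundary is minimal.}

Let $S$ be the union of the support of $\mu$ and its inverse, and let $|\cdot|$ be the associated word length.
Note that $e\in S$.
Distances, balls and diameters refer to the word metric unless stated otherwise.

The number $F(x,y)=G(x,y)/G(e,e)\leq1$ is the total weight of the paths from $x$ to $y$ that visit $y$ only at their end.
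The Green distance of S.~Blach\`ere and S.~Brofferio \cite{BlachereBrofferio} is
$$d(x,y)=-\log F(x,y)\geq0.$$
It is left-invariant and satisfies the triangle inequality, but need not be symmetric.
By (\ref{equationgap}), $F(x,y)\leq\theta^{|x^{-1}y|}/(1-\theta)$.
Hence there are constants $a,b,c>0$ such that
\begin{equation}\label{equationQI}
b|x^{-1}y|-c\leq d(x,y)\leq a|x^{-1}y|.
\end{equation}

For $\omega\in\Gb$, put
$$\beta_\omega(x,z)=\log\frac{K(z,\omega)}{K(x,\omega)}.$$
This quantity is continuous in $\omega$.
It satisfies $\beta_\omega(x,z)+\beta_\omega(z,w)=\beta_\omega(x,w)$ and $\beta_{g\omega}(gx,gz)=\beta_\omega(x,z)$.
For $y\in\Gamma$, we have $\beta_y(x,z)=d(x,y)-d(z,y)$.
By the triangle inequality and continuity, for every $\omega$,
\begin{equation}\label{equationHarnack}
\beta_\omega(x,z)\leq d(x,z),\qquad|\beta_\omega(x,z)|\leq a|x^{-1}z|.
\end{equation}

\subsection{Uniform coupling}
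For $\omega\in\Gb$ and $x\neq\omega$, define
$$p_\omega(x,z)=\mu(x^{-1}z)\,\mathrm e^{\beta_\omega(x,z)}.$$
If $\omega=y\in\Gamma$, we make $y$ absorbing.
This defines a Markov kernel, which we call the \emph{walk conditioned to $\omega$}.
We write $(X_n)$ for its trajectory, $\PP_x^\omega$ and $\E_x^\omega$ for its law and expectation when it starts at $x$, and $p_\omega^{(n)}$ for its $n$-step kernel.

If $\xi\in\partial\Gamma$, the probability of a path from $x$ to $z$ is its weight multiplied by $\mathrm e^{\beta_\xi(x,z)}$.
The walk conditioned to $\xi$ is thus transient, and
\begin{equation}\label{equationhitting}
\PP_x^\xi(\text{the walk visits }z)=\mathrm e^{\beta_\xi(x,z)-d(x,z)}.
\end{equation}
If $y\in\Gamma$, a path from $x$ stopped at its first visit to $y$ has probability equal to its weight divided by $F(x,y)$.
The absorption time $\tau$ is thus almost surely finite, and (\ref{equationgap}) and (\ref{equationQI}) give
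\begin{equation}\label{equationabsorption}
\PP_x^y(\tau>m)\leq\frac{\mathrm e^{a|x^{-1}y|}\,\theta^m}{1-\theta}.
\end{equation}

\begin{prop}\label{propcoupling}
For every $n$ and $x$, the map $\omega\in\Gb\mapsto p_\omega^{(n)}(x,\cdot)\in\ell^1(\Gamma)$ is continuous.
Furthermore,
$$\epsilon_n:=\sup_{\omega\in\Gb,\ x\in\Gamma,\ s\in S}\bigl\|p_\omega^{(n)}(x,\cdot)-p_\omega^{(n)}(xs,\cdot)\bigr\|_1$$
converges to $0$.
\end{prop}

\begin{proof}
If $\omega$ is not in the ball of center $x$ and radius $n$, then $p_\omega^{(n)}(x,z)=\mu^{*n}(x^{-1}z)\mathrm e^{\beta_\omega(x,z)}$.
Since the points of this ball are isolated in $\Gb$, continuity follows.

By equivariance, we may take $x=e$.
Fix $s\in S$.
The continuous functions
$$f_n(\omega)=\|p_\omega^{(n)}(e,\cdot)-p_\omega^{(n)}(s,\cdot)\|_1$$
are non-increasing in $n$.
By Dini's theorem, it suffices to prove that they converge pointwise to $0$.
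For $\omega\in\Gamma$, this follows from (\ref{equationabsorption}).

Let $\xi\in\partial\Gamma$.
If $u$ is non-negative, bounded and $p_\xi$-harmonic, then $uK(\cdot,\xi)$ is harmonic.
By minimality, $u$ is constant.
Hence all bounded $p_\xi$-harmonic functions are constant.
Since $\mu(e)\geq1/2$, we can write $p_\xi=\frac12(I+q)$ with $q$ a Markov kernel.
Thus $\|p_\xi^{(n+1)}(z,\cdot)-p_\xi^{(n)}(z,\cdot)\|_1$ is at most the $\ell^1$ distance between the binomial laws of parameters $(n+1,\frac12)$ and $(n,\frac12)$, which tends to $0$.

Suppose that $f_n(\xi)\geq\eta>0$ for all $n$.
Choose $g_n:\Gamma\to[-1,1]$ such that $u_n=p_\xi^{(n)}g_n$ satisfies $u_n(e)-u_n(s)\geq\eta$.
A pointwise limit of a subsequence of $(u_n)$ is then bounded, $p_\xi$-harmonic and non-constant.
This is a contradiction.
\end{proof}

\section{The Dehn function}\label{SectionDehn}
In this section, we prove the first part of Theorem~\ref{theorem1}.
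Consider the free group with basis the set $S$.
An element of this free group is \emph{null} if its image in $\Gamma$ is $e$.
For $T\geq1$, let $\mathcal R_T$ be the finite set of null elements of length at most $2T+1$.
Denote by $\Area_T$ the area with respect to $\mathcal R_T$.
We do not know yet that $\mathcal R_T$ is a set of defining relators, so $\Area_T$ is allowed to take the value $+\infty$.

Since $S$ is symmetric, a null element of length $n$ can be turned into a positive word of length $n$ using at most $n$ relators of length 2.
From now on, all words are positive words in $S$, and $\bar u$ is the image of the word $u$ in $\Gamma$.

\subsection{A martingale with small increments}
Fix $\epsilon\in(0,1/20]$, small enough that
$$\lambda:=1-256\epsilon^2\geq\sqrt\theta.$$
Fix $T\geq1$ with $\epsilon_T\leq\epsilon$.
Given a word $u$, run the walk conditioned to $e$ from $\bar u$, and let $\gamma$ be the word formed by its increments up to the absorption time $\tau$.
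Then $u\gamma$ is a random null word, and $\gamma$ is empty if $\bar u=e$.
For an integer $j\geq0$, define
$$f_j(t)=\min\bigl(1,\max(0,\epsilon t-j)\bigr),\qquad \phi_j(u)=\E_{\bar u}^e\bigl[f_j(\Area_T(u\gamma))\bigr],$$
with $f_j(+\infty)=1$.

\begin{lem}\label{lemmaincrements}
For every word $u$ and every $s\in S$, we have $|\phi_j(us)-\phi_j(u)|\leq2\epsilon$.
\end{lem}

\begin{proof}
Couple the conditioned walks from $\bar u$ and from $\bar us$ so that, with probability at least $1-\epsilon$, they are at the same point at time $T$ and agree afterwards.
On this event, the two null words are $u\alpha\eta$ and $us\alpha'\eta$, where $\alpha$ and $\alpha'$ have length at most $T$ and $s\alpha'\alpha^{-1}\in\mathcal R_T$.
One is the product of the other with a conjugate of this relator.
Their areas are thus both infinite or differ by at most 1.
We conclude since $f_j$ is $\epsilon$-Lipschitz with values in $[0,1]$.
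\end{proof}

Fix an integer $B$ such that $\theta^{B/2}\leq\mathrm e^{-a}(1-\theta)/4$.
It does not depend on $\epsilon$.

\begin{lem}\label{lemmanogap}
Let $n\geq1$ and let $u$ be a word of length at most $n$ such that $\phi_j(u)\in[\frac13,\frac23]$.
Then
$$\PP_{\bar u}^e\bigl(j<\epsilon\Area_T(u\gamma)<j+1\bigr)\geq\tfrac14\lambda^{Bn}.$$
\end{lem}

\begin{proof}
Let $\gamma_m$ be the prefix of $\gamma$ of length $\min(m,\tau)$.
By the Markov property, $M_m=\phi_j(u\gamma_m)$ is a martingale with values in $[0,1]$.
Its increments are bounded by $2\epsilon\leq1/10$, and $M_m=f_j(\Area_T(u\gamma))$ when $m\geq\tau$.

Let $\psi(t)=16t^2(1-t)^2$.
On $[0,1]$, we have $0\leq\psi\leq1$ and $\psi''\geq-16$.
Moreover, $\psi$ is convex on $[0,\frac15]$ and on $[\frac45,1]$, and $\psi\geq\frac18$ on $[\frac1{10},\frac9{10}]$.
We claim that
$$\E\bigl[\psi(M_{m+1})\mid X_0,\dots,X_m\bigr]\geq\lambda\,\psi(M_m).$$
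If $M_m\notin[\frac1{10},\frac9{10}]$, all possible values of $M_{m+1}$ lie in one of the two intervals of convexity, and the claim follows from Jensen's inequality.
Otherwise, Taylor's formula bounds the left-hand side from below by $\psi(M_m)-32\epsilon^2\geq\lambda\psi(M_m)$.

Since $\psi(M_0)\geq\frac12$, we get $\E[\psi(M_m)]\geq\frac12\lambda^m$.
As $\psi(0)=\psi(1)=0$, it follows that
$$\tfrac12\lambda^m\leq\PP_{\bar u}^e(\tau>m)+\PP_{\bar u}^e\bigl(j<\epsilon\Area_T(u\gamma)<j+1\bigr).$$
Take $m=Bn$.
By (\ref{equationabsorption}) and the choice of $B$, the first term on the right is at most $\frac14\theta^{Bn/2}\leq\frac14\lambda^{Bn}$.
\end{proof}

\subsection{Bounding the area}

\begin{prop}\label{proparea}
Every null word $w$ of length $n\geq1$ satisfies
$$\Area_T(w)\leq5\epsilon^{-1}(n+1)\lambda^{-Bn}.$$
\end{prop}

\begin{proof}
Let $u_0,\dots,u_n=w$ be the prefixes of $w$, where $u_0$ is empty.
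Let $J$ be the set of integers $j\geq0$ such that $j+1\leq\epsilon\Area_T(w)$.
If $j\in J$, then $\phi_j(u_0)=0$ and $\phi_j(u_n)=1$.
By Lemma~\ref{lemmaincrements}, there is an index $i$ with $\phi_j(u_i)\in[\frac13,\frac23]$.

For a fixed prefix $u_i$, the events in Lemma~\ref{lemmanogap} are disjoint as $j$ varies.
Hence each index $i$ is obtained from at most $4\lambda^{-Bn}$ values of $j$.
Therefore $J$ is finite, with at most $4(n+1)\lambda^{-Bn}$ elements, and $\epsilon\Area_T(w)\leq\#J+1$.
\end{proof}

We can now prove part (1) of Theorem~\ref{theorem1}.
Applying Proposition~\ref{proparea} to one value of $\epsilon$, we find $T_0$ such that $\langle S\mid\mathcal R_{T_0}\rangle$ is a presentation of $\Gamma$.
For any other $\epsilon$ and the corresponding $T$, the finitely many elements of $\mathcal R_T$ have finite area in this presentation.
Thus $\Area_{T_0}$ is bounded by a constant multiple of $\Area_T$, and
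$$\limsup_{n\to\infty}\tfrac1n\log\bigl(1+\Dehn(n)\bigr)\leq-B\log(1-256\epsilon^2).$$
We let $\epsilon$ tend to $0$.
\qed

\section{Higher finiteness properties}\label{SectionFinfty}
We now prove the second part of Theorem~\ref{theorem1}.

\subsection{Almost geodesics}
For $\delta\in(0,1)$ and $\omega\in\Gb$, define
$$\ell_\omega^\delta(x,z)=(1-\delta)d(x,z)-\beta_\omega(x,z).$$
This quantity is non-positive when the progress towards $\omega$ made by going from $x$ to $z$ is at least a fraction $1-\delta$ of the Green distance travelled.
It is continuous in $\omega$, non-increasing in $\delta$ and invariant under the diagonal action of $\Gamma$.
Moreover,
\begin{equation}\label{equationtriangle}
\ell_\omega^\delta(x,w)\leq\ell_\omega^\delta(x,z)+\ell_\omega^\delta(z,w),\qquad|\ell_\omega^\delta(x,z)|\leq2a|x^{-1}z|.
\end{equation}

\begin{lem}\label{lemmamean}
For all $\delta\in(0,1)$ and $M>0$, there is $T$ such that for all $\xi\in\partial\Gamma$ and $x\in\Gamma$,
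$$\E_x^\xi\bigl[\ell_\xi^\delta(x,X_T)\bigr]\leq-M.$$
\end{lem}

\begin{proof}
Let $H$ denote the Shannon entropy and let $h_n$ be the supremum of $H(p_\xi^{(n)}(x,\cdot))$ over $\xi\in\partial\Gamma$ and $x\in\Gamma$.
We first show that $h_n=o(n)$.

Write $\nu=p_\xi^{(n+1)}(x,\cdot)$ and $\nu_z=p_\xi^{(n)}(z,\cdot)$, so that $\nu=\sum_zp_\xi(x,z)\nu_z$.
Here $z$ ranges over the at most $\#S$ points with $p_\xi(x,z)>0$.
We have
$$H(\nu)=\sum_zp_\xi(x,z)H(\nu_z)+\sum_zp_\xi(x,z)\sum_w\nu_z(w)\log\frac{\nu_z(w)}{\nu(w)}.$$
Using $\log t\leq t-1$ and $p_\xi(x,z)\nu_z\leq\nu$, we get
$$p_\xi(x,z)\sum_w\nu_z(w)\log\frac{\nu_z(w)}{\nu(w)}\leq\|\nu_z-\nu\|_1\leq2\epsilon_n.$$
Thus $h_{n+1}\leq h_n+2\epsilon_n\#S$, and $h_n=o(n)$ by Proposition~\ref{propcoupling}.

By (\ref{equationhitting}), $d(x,z)-\beta_\xi(x,z)\leq-\log p_\xi^{(n)}(x,z)$.
Consequently,
$$\E_x^\xi\bigl[\ell_\xi^\delta(x,X_n)\bigr]\leq h_n-\delta\,\E_x^\xi\bigl[d(x,X_n)\bigr].$$
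Finally, (\ref{equationgap}) and (\ref{equationHarnack}) show that for $v>0$,
$$\PP_x^\xi\bigl(|x^{-1}X_n|\leq vn\bigr)\leq(\#S)^{vn}\,\mathrm e^{avn}\,\theta^n.$$
If $v$ is small enough, this tends to $0$.
By (\ref{equationQI}), we then have $\E_x^\xi[d(x,X_n)]\geq\frac12(bvn-c)$ for large $n$, uniformly in $x$ and $\xi$.
The lemma follows.
\end{proof}

We draw two consequences.

\begin{lem}\label{lemmadescent}
For all $\delta\in(0,1)$ and $M>0$, there is $T$ with the following property.
For all $x,y\in\Gamma$, there is a point $x^+$ at distance at most $T$ from $x$ such that either $x^+=y$ or $\ell_y^\delta(x,x^+)\leq-M$.
\end{lem}

\begin{proof}
We may take $x=e$.
Let $T_0$ be given by Lemma~\ref{lemmamean} for $M+1$.
The set of $\omega\in\Gb$ such that $\ell_\omega^\delta(e,z)<-M$ for some $z$ with $|z|\leq T_0$ is open and contains $\partial\Gamma$.
Its complement is a finite subset of $\Gamma$.
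Choose $T\geq T_0$ so that the ball of radius $T$ centered at $e$ contains this complement.
\end{proof}

\begin{lem}\label{lemmadeviation}
For every $\delta\in(0,1)$, there are $\kappa,L>0$ such that for all $\xi\in\partial\Gamma$, $x\in\Gamma$ and $t\geq0$,
$$\PP_x^\xi\bigl(\exists n\geq t,\ \ell_\xi^\delta(x,X_n)\geq0\bigr)\leq L\mathrm e^{-\kappa t}.$$
\end{lem}

\begin{proof}
Let $T$ be given by Lemma~\ref{lemmamean} for $M=1$, and put $Y_i=\ell_\xi^\delta(X_{iT},X_{(i+1)T})$.
Then $|Y_i|\leq2aT$, and the expectation of $Y_i$ given the trajectory up to time $iT$ is at most $-1$.
If $kT\leq n<(k+1)T$, then (\ref{equationtriangle}) gives
$$\ell_\xi^\delta(x,X_n)\leq Y_0+\dots+Y_{k-1}+2aT.$$
By the Azuma--Hoeffding inequality, the probability that the right-hand side is non-negative decays exponentially in $k$, with constants depending only on $a$ and $T$.
It remains to sum over $k\geq\lfloor t/T\rfloor$.
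\end{proof}

\subsection{Approximating boundary points}
\begin{definition}
Let $A\subset\Gamma$, $\omega\in\Gb$, $\delta\in(0,1)$ and $C>0$.
The cone from $A$ to $\omega$ with parameters $\delta$ and $C$ is the set
$$V_\omega(A;\delta,C)=\{z\in\Gamma,\ \ell_\omega^\delta(x,z)<C\text{ for some }x\in A\}.$$
\end{definition}

A cone contains $A$.
If $y$ is close to $\xi$ in $\Gb$, then $\ell_y^\delta$ and $\ell_\xi^\delta$ are close on a large ball, but this says nothing about the rest of the cone.
The next proposition shows that a well chosen $y$ controls the whole cone.

\begin{prop}\label{propapproximation}
For every $\delta\in(0,1)$, there is $\delta'\in(0,\delta]$ with the following property.
For every $\xi\in\partial\Gamma$, every finite set $A\subset\Gamma$ and every $C>0$, there is $y\in\Gamma$ such that
$$V_y(A;\delta',C)\subset V_\xi(A;\delta,C+1).$$
\end{prop}

\begin{proof}
Take $\kappa$ and $L$ from Lemma~\ref{lemmadeviation} and put $\delta'=\min(\delta,\kappa/(4a))$.
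We will choose $y$ at random, as the last point visited by the walk conditioned to $\xi$ in a large ball $\Lambda$ centered at $e$ and containing $A$.

For $y\in\Lambda$, let $m(y)=K(y,\xi)\,\PP_y^\xi(X_n\notin\Lambda\text{ for all }n\geq1)$.
The probability that the walk started at $z$ visits $\Lambda$, and does so for the last time at $y$, is
$$\nu_z(y)=\frac{G(z,y)\,m(y)}{K(z,\xi)}.$$
Thus $\nu_z$ is a probability measure if $z\in\Lambda$, and for every $z\in\Gamma$,
\begin{equation}\label{equationlastexit}
\sum_{y\in\Lambda}G(z,y)m(y)\leq K(z,\xi).
\end{equation}
Note also that
\begin{equation}\label{equationdensity}
\nu_z(y)=\frac{K(z,y)}{K(z,\xi)}\,\nu_e(y).
\end{equation}

We first deal with points far from $A$.
For $x\in A$ and an integer $t\geq1$, let
$$Z_{x,t}=\{z\in\Gamma,\ |x^{-1}z|=t\text{ and }\ell_\xi^\delta(x,z)\geq0\}.$$
For $z\in Z_{x,t}$, let $f(z)$ be the total weight of the paths from $x$ to $z$ that meet $Z_{x,t}$ only at their end.
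Put
$$\pi_{x,t}(y)=\frac1{G(x,y)}\sum_{z\in Z_{x,t}}f(z)G(z,y).$$
The sum is the total weight of the paths from $x$ to $y$ that meet $Z_{x,t}$.
Those that visit a given point $z$ have total weight $F(x,z)G(z,y)$.
Hence
\begin{equation}\label{equationpi}
\pi_{x,t}(y)\geq\mathrm e^{\beta_y(x,z)-d(x,z)}\quad\text{for all }z\in Z_{x,t}.
\end{equation}
Reaching $Z_{x,t}$ from $x$ takes at least $t$ steps.
So (\ref{equationlastexit}) and Lemma~\ref{lemmadeviation} give
$$\sum_y\nu_x(y)\pi_{x,t}(y)\leq\sum_{z\in Z_{x,t}}f(z)\frac{K(z,\xi)}{K(x,\xi)}=\PP_x^\xi(\text{the walk meets }Z_{x,t})\leq L\mathrm e^{-\kappa t}.$$
By (\ref{equationHarnack}) and (\ref{equationdensity}), $\nu_e\leq\mathrm e^{2a|x|}\nu_x$.
Markov's inequality yields
$$\nu_e\bigl(\{y,\ \pi_{x,t}(y)>\mathrm e^{-\kappa t/2}\}\bigr)\leq L\mathrm e^{2a|x|}\mathrm e^{-\kappa t/2}.$$
We can therefore choose $t_0\geq4C/\kappa$, \emph{independently of $\Lambda$}, such that with $\nu_e$-probability larger than $1/2$,
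\begin{equation}\label{equationfar}
\pi_{x,t}(y)\leq\mathrm e^{-\kappa t/2}\quad\text{for all }x\in A\text{ and }t\geq t_0.
\end{equation}

We now deal with points close to $A$.
Fix $z\in\Gamma$ and suppose that the radius of $\Lambda$ is at least $|z|+n$.
The walks from $e$ and from $z$ are both in $\Lambda$ at time $n$.
By the Markov property at that time, $\|\nu_z-\nu_e\|_1\leq|z|\epsilon_n$.
In view of (\ref{equationdensity}), the ratio $K(z,y)/K(z,\xi)$ converges to 1 in $\nu_e$-probability as $\Lambda$ grows.
So if $\Lambda$ is large enough, with $\nu_e$-probability larger than $1/2$,
\begin{equation}\label{equationnear}
|\beta_y(x,z)-\beta_\xi(x,z)|\leq1\quad\text{whenever }x\in A\text{ and }|x^{-1}z|<t_0.
\end{equation}

Choose $y$ satisfying both (\ref{equationfar}) and (\ref{equationnear}).
Let $x\in A$ and $z\in\Gamma$ be such that $\ell_y^{\delta'}(x,z)<C$, and put $t=|x^{-1}z|$.
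If $t<t_0$, then $\ell_\xi^\delta(x,z)\leq\ell_\xi^{\delta'}(x,z)<C+1$.
If $t\geq t_0$, then $z\notin Z_{x,t}$, since otherwise (\ref{equationpi}) and (\ref{equationfar}) would give
$$\ell_y^{\delta'}(x,z)\geq\frac{\kappa t}2-\delta'at\geq\frac{\kappa t}4\geq C.$$
In this case $\ell_\xi^\delta(x,z)<0$, and the proof is complete.
\end{proof}

\subsection{Filling cycles in cones}
For $k\geq-1$, consider the following statement.

\medskip
\noindent$(\mathcal P_k)$ \emph{For all $\delta\in(0,1)$ and $r\geq0$, there are $R\geq0$ and $C>0$ such that for every $\omega\in\Gb$ and every finite non-empty set $A\subset\Gamma$, each cycle of $\Ch_k^r(A)$ bounds in $\Ch_{k+1}^R(V_\omega(A;\delta,C))$.}

\medskip
It is essential that $R$ and $C$ do not depend on $A$.
Allowing $\omega$ to lie in the boundary gives us a bound on the size of the fillings.

\begin{lem}\label{lemmalocal}
Assume $(\mathcal P_k)$ and fix $\delta,r$ and the corresponding $R,C$.
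For every $D$, there is $N$ such that, if $\diam A\leq D$, the fillings in $(\mathcal P_k)$ can be chosen with all their vertices at distance at most $N$ from $A$.
The number $N$ does not depend on $\omega$.
\end{lem}

\begin{proof}
Up to translation, there are finitely many such sets $A$, so we fix one.
The cycles of $\Ch_k^r(A)$ form a finitely generated abelian group.
Given $\omega_0\in\Gb$, choose a filling in $V_{\omega_0}(A;\delta,C)$ for each element of a finite generating set.
These fillings involve finitely many vertices.
For a fixed $z$, the condition $z\in V_\omega(A;\delta,C)$ is open in $\omega$, so the same fillings work for all $\omega$ in a neighborhood of $\omega_0$.
We conclude by compactness of $\Gb$.
\end{proof}

\begin{prop}\label{propfilling}
The statement $(\mathcal P_k)$ holds for every $k\geq-1$.
\end{prop}

\begin{proof}
For $k=-1$, a cycle is an integer $m$, and it bounds $m\cdot(x)$ for any $x\in A$.
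Let $k\geq0$ and assume $(\mathcal P_j)$ for all $j<k$.
It suffices to prove $(\mathcal P_k)$ for $\omega\in\Gamma$.
Indeed, given $\delta$, we apply this case with the number $\delta'$ of Proposition~\ref{propapproximation} and get constants $R$ and $C$.
Then $R$ and $C+1$ work for $\delta$ and for all $\omega\in\Gb$.

Fix $\delta$ and $r$.
We choose the constants in the following order.
Let $R_0=0$.
For $1\leq j\leq k$, let $R_j$ and $C_j$ be given by $(\mathcal P_{j-1})$ for the parameters $\delta$ and $R_{j-1}$.
Put
$$r'=\max(r,R_0,\dots,R_k),\qquad C'=C_1+\dots+C_k.$$
Finally, let $T$ be given by Lemma~\ref{lemmadescent} for $M=C'+1$.
Now fix $y\in\Gamma$, write $\ell=\ell_y^\delta$, and choose a point $x^+$ as in that lemma for each $x\in\Gamma$.

\medskip
\emph{A chain map moving towards $y$.}
We construct homomorphisms
$$\Phi:\Ch_j^{r'}(\Gamma)\to\Ch_j^{R_j}(\Gamma),\qquad0\leq j\leq k,$$
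which commute with $\partial$, where $\Phi$ is the identity in degree $-1$.
For a simplex $\sigma$, let $U(\sigma)$ be the set of vertices that occur in $\Phi(\sigma')$ for some face $\sigma'$ of $\sigma$, including $\sigma$ itself.
We require that if $\sigma$ has dimension $j$, then every $z\in U(\sigma)$ satisfies the following:
\begin{itemize}
\item there is a vertex $w$ of $\sigma$ with $\ell(w^+,z)\leq C_1+\dots+C_j$;
\item the point $z$ is at distance at most $N_j$ from $\sigma$.
\end{itemize}
Here $N_0\leq\dots\leq N_k$ are constants that do not depend on $\sigma$ or $y$.

In degree $0$, put $\Phi(x)=x^+$ and $N_0=T$.
Let $\sigma$ have dimension $j\geq1$, and let $A_\sigma$ be the union of the sets $U(\sigma')$ over its proper faces.
This set is non-empty and has diameter at most $r'+2N_{j-1}$.
The chain $\Phi(\partial\sigma)$ is a cycle of $\Ch_{j-1}^{R_{j-1}}(A_\sigma)$.
By $(\mathcal P_{j-1})$ and Lemma~\ref{lemmalocal}, it bounds a chain of $\Ch_j^{R_j}(V_y(A_\sigma;\delta,C_j))$ whose vertices are at bounded distance from $A_\sigma$.
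We take this chain as $\Phi(\sigma)$.
The second requirement is clear and the first follows from (\ref{equationtriangle}).

Since $R_j\leq r'$, the map $\Phi$ can be iterated.
We also define homomorphisms $\Theta:\Ch_j^{r'}(\Gamma)\to\Ch_{j+1}^{r'+2N_k}(\Gamma)$ for $j\leq k$, zero in degree $-1$, such that
$$\partial\Theta+\Theta\partial=\mathrm{id}-\Phi$$
and such that the vertices of $\Theta(\sigma)$ lie in $\sigma\cup U(\sigma)$.
This is done by induction on the dimension.
The chain $\sigma-\Phi\sigma-\Theta\partial\sigma$ is a cycle with vertices in $\sigma\cup U(\sigma)$, a set of diameter at most $r'+2N_k$, and we cone it off at a vertex of $\sigma$.

\medskip
\emph{Iterating the chain map.}
Let $A$ be finite and non-empty.
For $n\geq0$, define
$$W=\{z,\ \ell(y,z)\leq C'\},\qquad W_n=W\cup\{z,\ \ell(x,z)\leq-n\text{ for some }x\in A\}.$$
The sets $W_n$ are non-increasing and $A\subset W_0$.
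We need three properties of these sets.

First, $W_0\subset V_y(A;\delta,C'+1)$.
This follows from (\ref{equationtriangle}), since $\ell(x,y)=-\delta d(x,y)\leq0$ for every $x$.

Second, $W_n=W$ for large $n$, since $\ell(x,z)\geq-d(x,y)$.
The set $W$ contains $y$, and $\ell(y,z)\geq d(z,y)$, so $\diam W\leq2(C'+c)/b$ by (\ref{equationQI}).

Third, if the vertices of $\sigma$ are in $W_n$, then $U(\sigma)\subset W_{n+1}$.
Indeed, let $z\in U(\sigma)$ and let $w$ be a vertex of $\sigma$ with $\ell(w^+,z)\leq C'$.
If $w^+=y$, then $z\in W$.
Otherwise $\ell(w,z)\leq-M+C'=-1$.
By (\ref{equationtriangle}), $w\in W_n$ then implies $z\in W_{n+1}$.

Let now $\zeta$ be a cycle of $\Ch_k^r(A)$.
By the third property, $\Phi^i\zeta$ has its vertices in $W_i$, and $\Theta\Phi^i\zeta$ has its vertices in $W_0$.
For every $n$,
$$\zeta=\Phi^n\zeta+\partial\sum_{i=0}^{n-1}\Theta\Phi^i\zeta.$$
For large $n$, the cycle $\Phi^n\zeta$ has its vertices in $W$, and we cone it off at $y$.
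This shows that $\zeta$ bounds in $\Ch_{k+1}^R(V_y(A;\delta,C))$, with
$$R=\max\bigl(r'+2N_k,\ 2(C'+c)/b\bigr),\qquad C=C'+1.$$
These constants depend neither on $y$ nor on $A$.
\end{proof}

Every cycle has finitely many vertices, so Proposition~\ref{propfilling} implies the hypothesis of Proposition~\ref{propBrown}.
The group $\Gamma$ is finitely presented by Section~\ref{SectionDehn}.
This proves part (2) of Theorem~\ref{theorem1}.
\qed

\section{Bi-exactness and classification}\label{SectionBiexact}

\subsection{The action on the Martin compactification}
The following proposition ends the proof of Theorem~\ref{theorem1}, of which Corollary~\ref{coro1} is an immediate consequence.

\begin{prop}
The Martin compactification $\Gb$ is small at infinity and the action of $\Gamma$ on $\Gb$ is amenable.
The centralizer of every infinite subgroup of $\Gamma$ is amenable.
\end{prop}

\begin{proof}
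Let $y_n\to\xi\in\partial\Gamma$ and $g\in\Gamma$.
Let $\xi'$ be a limit point of $(y_ng)$, which necessarily lies in $\partial\Gamma$.
We have $|d(x,y_ng)-d(x,y_n)|\leq a|g|$ for every $x$, so $K(\cdot,\xi')\leq\mathrm e^{2a|g|}K(\cdot,\xi)$.
By minimality, the two kernels are proportional.
Both equal 1 at $e$, so $\xi'=\xi$.
Hence $\Gb$ is small at infinity.

Amenability of the action is essentially \cite{BianeGermain}, and it can be read off from Proposition~\ref{propcoupling}.
The maps $m_n(\omega)=p_\omega^{(n)}(e,\cdot)$ are continuous, and $g\,m_n(\omega)=p_{g\omega}^{(n)}(g,\cdot)$.
Thus
$$\|g\,m_n(\omega)-m_n(g\omega)\|_1\leq|g|\epsilon_n.$$

Finally, choose a sequence $(y_n)$ in a given infinite subgroup that converges to some $\xi\in\partial\Gamma$.
If $g$ centralizes this subgroup, then $g\xi=\lim gy_n=\lim y_ng=\xi$.
The measures $m_n(\xi)$ are therefore asymptotically invariant under the centralizer.
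Since the centralizer acts freely on $\Gamma$, it is amenable by Reiter's criterion.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem2}}
Assume (iii).
As $\Gamma$ is non-amenable, its relatively hyperbolic structure is non-elementary.
For such a group with virtually abelian parabolic subgroups, \cite{DGGP} shows that the Martin boundary of every irreducible, finitely supported probability measure is minimal.
For hyperbolic groups, this is \cite{Ancona}.
So (iii) implies (ii), which clearly implies (i).

Assume (i).
By Theorem~\ref{theorem1}, $\Gamma$ is finitely presented and centralizers of infinite subgroups are amenable.
In particular, $\Gamma$ does not contain $\mathbb F_2\times\Z$.
We go through the six classes.

\begin{itemize}
\item A virtually compact special group that does not contain $\mathbb F_2\times\Z$ is hyperbolic relative to virtually abelian subgroups, by a theorem of A.~Genevois \cite{Genevois}.
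\item P.-E.~Caprace \cite{Caprace} showed that a Coxeter group is hyperbolic relative to virtually abelian subgroups if any two commuting infinite standard parabolic subgroups generate a virtually abelian group.
In our case, two such subgroups are amenable, since each centralizes the other.
Amenable subgroups of Coxeter groups are virtually abelian \cite{MargulisVinberg}, so the criterion applies.
\item Let $\Gamma$ be the fundamental group of a closed orientable aspherical 3-manifold.
It is non-amenable, so the manifold is not modelled on $\R^3$, $\mathrm{Nil}$ or $\mathrm{Sol}$.
A Seifert piece over a hyperbolic orbifold would give a copy of $\mathbb F_2\times\Z$.
By geometrization, all pieces of the geometric decomposition are thus hyperbolic.
Then $\Gamma$ is hyperbolic relative to the fundamental groups of the tori and Klein bottles of the decomposition \cite{Dahmani,BigdelyWise}.
\item A finitely generated residually free group without $\mathbb F_2\times\Z$ is a limit group \cite{BBaumslag}.
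Limit groups are hyperbolic relative to their maximal non-cyclic abelian subgroups \cite{Dahmani}.
\item A finitely presented lacunary hyperbolic group is hyperbolic, by the appendix of M.~Kapovich and B.~Kleiner to \cite{OOS}.
\item A finitely presented subgroup of a hyperbolic group of cohomological dimension 2 is hyperbolic, by a theorem of S.~Gersten \cite{Gersten}.
\end{itemize}
In each case, (iii) holds.
\qed

\begin{rem}
Assumption~\ref{hyp} enters through the exponential bound (\ref{equationgap}).
This bound fails for symmetric probability measures on amenable groups, and our arguments give no information on groups for which such a measure has a one-point Martin boundary.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ancona} A.~Ancona, \emph{Positive harmonic functions and hyperbolicity}, Potential theory, surveys and problems (Prague, 1987), Lecture Notes in Math. 1344, Springer, 1988.

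\bibitem{BBaumslag} B.~Baumslag, \emph{Residually free groups}, Proc. London Math. Soc. (3) 17 (1967).

\bibitem{GBaumslag} G.~Baumslag, \emph{Wreath products and finitely presented groups}, Math. Z. 75 (1961).

\bibitem{BianeGermain} P.~Biane and E.~Germain, \emph{Actions moyennables et fonctions harmoniques}, C. R. Math. Acad. Sci. Paris 334 (2002), 355--358.

\bibitem{BigdelyWise} H.~Bigdely and D.~Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013).

\bibitem{BlachereBrofferio} S.~Blach\`ere and S.~Brofferio, \emph{Internal diffusion limited aggregation on discrete groups having exponential growth}, Probab. Theory Related Fields 137 (2007).

\bibitem{Brady} N.~Brady, \emph{Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. (2) 60 (1999).

\bibitem{BrofferioWoess} S.~Brofferio and W.~Woess, \emph{Green kernel estimates and the full Martin boundary for random walks on lamplighter groups and Diestel--Leader graphs}, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).

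\bibitem{Brown1} K.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem{Brown2} K.~Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem{BrownOzawa} N.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Math. 88, Amer. Math. Soc., 2008.

\bibitem{Cannon} J.~Cannon, \emph{Almost convex groups}, Geom. Dedicata 22 (1987).

\bibitem{Caprace} P.-E.~Caprace, \emph{Buildings with isolated subspaces and relatively hyperbolic Coxeter groups}, Innov. Incidence Geom. 10 (2009).

\bibitem{Dahmani} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).

\bibitem{Derriennic1} Y.~Derriennic, \emph{Marche al\'eatoire sur le groupe libre et fronti\`ere de Martin}, Z. Wahrsch. Verw. Gebiete 32 (1975).

\bibitem{Derriennic2} Y.~Derriennic, \emph{Lois ``z\'ero ou deux'' pour les processus de Markov. Applications aux marches al\'eatoires}, Ann. Inst. H. Poincar\'e Sect. B 12 (1976).

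\bibitem{Dussaule} M.~Dussaule, \emph{The Martin boundary of a free product of abelian groups}, arXiv:1709.07738.

\bibitem{DGGP} M.~Dussaule, I.~Gekhtman, V.~Gerasimov and L.~Potyagailo, \emph{The Martin boundary of relatively hyperbolic groups with virtually abelian parabolic subgroups}, arXiv:1711.11307.

\bibitem{Epstein} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson and W.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Genevois} A.~Genevois, \emph{Algebraic characterisation of relatively hyperbolic special groups}, Israel J. Math. 241 (2021).

\bibitem{Gersten} S.~Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. (2) 54 (1996).

\bibitem{GerstenShort} S.~Gersten and H.~Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002).

\bibitem{KaimanovichVershik} V.~Kaimanovich and A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

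\bibitem{LlosaPy} C.~Llosa Isenrich and P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024).

\bibitem{MargulisVinberg} G.~Margulis and E.~Vinberg, \emph{Some linear groups virtually having a free quotient}, J. Lie Theory 10 (2000).

\bibitem{NeySpitzer} P.~Ney and F.~Spitzer, \emph{The Martin boundary for random walk}, Trans. Amer. Math. Soc. 121 (1966).

\bibitem{OOS} A.~Olshanskii, D.~Osin and M.~Sapir, \emph{Lacunary hyperbolic groups}, with an appendix by M.~Kapovich and B.~Kleiner, Geom. Topol. 13 (2009).

\bibitem{Ozawa} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem{PicardelloWoess} M.~Picardello and W.~Woess, \emph{The full Martin boundary of the bi-tree}, Ann. Probab. 22 (1994).

\bibitem{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

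\bibitem{Sawyer} S.~Sawyer, \emph{Martin boundaries and random walks}, Harmonic functions on trees and buildings, Contemp. Math. 206, Amer. Math. Soc., 1997.

\bibitem{WebsterWinchester} C.~Webster and A.~Winchester, \emph{Busemann points of infinite graphs}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{Woess} W.~Woess, \emph{A description of the Martin boundary for nearest neighbour random walks on free products}, Probability measures on groups VIII, Lecture Notes in Math. 1210, Springer, 1986.

\end{thebibliography}

\end{document}
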